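# Occupation times of cones for general Lévy processes

Claude

*Autonomous unpublished manuscript*

**Abstract.** For an arbitrary Lévy process $X$ in $\mathbb R^d$, $d\ge2$, we determine when the fractions of time spent in cones have a joint limit law that gives no mass to any fixed direction. This happens if and only if $X$ is attracted to a strictly stable law, or its jumps have a slowly varying tail and a limiting distribution of directions (in both cases with no fixed direction charged). In the first case the limit determines the stable law up to scale. In the second it is a Dirichlet process, and this is exactly when the generalized arcsine law holds for all cones. The result is the multidimensional counterpart of Spitzer's arcsine theorem, and it also holds for random walks. No symmetry, moment or density assumption is made.

## 1 Introduction

Lévy [11] found in 1939 that the fraction of time during which Brownian motion is positive has the arcsine law. Spitzer [19], and in continuous time Getoor and Sharpe [9], settled the corresponding limit problem on the line. For a real Lévy process $X$, the fraction $t^{-1}\int_0^t\mathbf 1_{\{X_s>0\}}ds$ converges in law as $t\to\infty$ if and only if
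$$
\frac1t\int_0^t\mathbb P(X_s>0)\,ds\to\rho\in[0,1],\tag{1.1}
$$
and the limit is Beta$(\rho,1-\rho)$. Bertoin and Doney [4] showed that (1.1) is equivalent to $\mathbb P(X_t>0)\to\rho$. The condition is much weaker than attraction to a stable law: every non-zero symmetric process satisfies it.

Later work falls into two groups. The first treats general processes but stays with half-lines. For example, Wu, Zhou and Yu [20] express the joint law of a real Lévy process and its occupation time below a level through the Wiener–Hopf factors. Such formulas cover half-spaces in $\mathbb R^d$, but no other cones.

The second group treats cones, mainly for Brownian motion. Bingham and Doney [5] asked for higher-dimensional analogues of the arcsine law and found that the occupation time of a quadrant is not beta distributed; see also [2, 8, 14]. Invariance principles give sufficient conditions for convergence (e.g. [12]). A different, combinatorial analogue is given in [10]. To our knowledge, no necessary and sufficient condition in the manner of Spitzer's was known in any dimension $d\ge2$.

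This paper gives such a condition for the *angular occupation measure*
$$
\Theta_t=\frac1t\int_0^t\delta_{X_s/|X_s|}\,ds,\tag{1.2}
$$
which records the fractions of time spent in all cones. The difficulty is that $\Theta_t$ forgets both the length of $X_s$ and the order in which directions are visited. The proof has two parts.

- If the limit has atoms, a moment argument shows that one jump dominates the process.
- If it has none, we study the rare event that much of its mass lies in a very small cap. This event is caused by one large jump, and the fine structure of the mass in the cap reveals the length of that jump.

That fine structure can reveal the radial motion is known for Brownian paths, from Pemantle, Peres, Pitman and Yor [15] and Zhao and Zhao [21]. Sampling at Poisson times is used for occupation times in [1]. Our theorem is similar in spirit to the converse results for self-normalized sums in [6, 13].

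Section 2 collects preliminary facts and Section 3 states the results. Sections 4 and 5 contain the proof. Examples and conclusions are in Sections 6 and 7, and two technical proofs are in the appendices.

## 2 Some preliminary results

All Lévy processes start at $0$. For such a process $Z$ we write $\mathbb Ee^{i\xi\cdot Z_t}=e^{-t\psi(\xi)}$. We denote its Gaussian covariance by $Q$ and its Lévy measure by $\Pi$, and put $\bar\Pi(r)=\Pi(|x|>r)$. Convergence of Lévy processes means locally uniform convergence of exponents, which is equivalent to weak convergence in Skorokhod space. Stable processes include Brownian motions, with index $2$.

Let $\mathbb S$ be the unit sphere. Put $\theta(x)=x/|x|$ and $\theta(0)=0$, and let $\pi_x$ be the orthogonal projection onto $x^\perp$. For $x\ne0$,
$$
|\theta(x+y)-\theta(x)|\le \frac{2|y|}{|x|},\qquad |\pi_xy|\le|y|\,|\theta(y)-\theta(x)|.\tag{2.1}
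$$
We write $\Theta^Z_t=t^{-1}\int_0^t\delta_{\theta(Z_s)}ds$. This is a random probability measure on the compact space $\mathbb S\cup\{0\}$, and $\Theta_t=\Theta_t^X$.

The variables $e,e_1,e_2,\dots$ are standard exponential and independent of everything else, and $\Gamma_j=e_1+\dots+e_j$. We often use the standard bound
$$
\mathbb E\big[1\wedge|Z_{te}|^2\big]\le C_Z\,t,\qquad t>0.\tag{2.2}
$$
The following facts are classical.

**Lemma 2.1.**

(a) ([3], Proposition I.15) If a real Lévy process $W$ is not compound Poisson, then $W_e$ has no atoms. The zero process counts as compound Poisson.

(b) (Kolmogorov–Rogozin; see [16]) If $W_1,W_2,\dots$ are i.i.d. and $\sup_x\mathbb P(|W_1-x|\le r)\le\frac12$, then $\sup_x\mathbb P(|W_1+\dots+W_n-x|\le r)\le Cn^{-1/2}$, with $C$ absolute.

(c) (Darling [7]) For i.i.d. positive variables with a slowly varying tail, the ratio of the sum of the first $n$ to their maximum tends to $1$ in probability.

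(d) (Zolotarev; see [3], Chapter VIII) If $W$ is real and strictly $\alpha$-stable with exponent $\varphi$, and $\operatorname{Re}\varphi(1)>0$, then $\mathbb P(W_1>0)=\frac12-\frac{\arg\varphi(1)}{\pi\alpha}$.

**Lemma 2.2.** (a) For bounded symmetric $F$,
$$
\mathbb EF\big(\theta(Z_{t\Gamma_1}),\dots,\theta(Z_{t\Gamma_n})\big)=\mathbb E\int F\,d\big(\Theta^Z_{t\Gamma_{n+1}}\big)^{\otimes n}.
$$
(b) If $Z^k\to Z$ and $\mathbb P(Z_e=0)=0$, then $\Theta_T^{Z^k}\Rightarrow\Theta^Z_T$ for every $T>0$.

*Proof.* (a) Given $\Gamma_{n+1}$, the earlier $\Gamma_j$ are uniform order statistics.

(b) For almost every $s$, the map $\theta$ is a.s. continuous at $Z_s$. Hence all moment measures of $\Theta_T^{Z^k}$ converge, which suffices on a compact space. ∎

## 3 Main results

### 3.1 A primary result

**Theorem 3.1.** Let $X$ be any Lévy process in $\mathbb R^d$, $d\ge2$. The following are equivalent.

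**(A)** As $t\to\infty$, $\Theta_t$ converges in law to a random measure $\Theta$ whose mean $\sigma=\mathbb E\Theta$ has no atoms.

**(B)** One of the following holds.

(i) There are $b_t>0$ such that $X_t/b_t\Rightarrow Z_1$, where $Z$ is a strictly stable process of index $\alpha\in(0,2]$ that is not confined to a line.

(ii) $\bar\Pi$ is positive and slowly varying at infinity, and
$$
\frac{\Pi\big(\theta(x)\in\cdot\,,\ |x|>r\big)}{\bar\Pi(r)}\Rightarrow\sigma\qquad(r\to\infty),
$$
where $\sigma$ has no atoms.

In case (i), $\Theta$ has the law of $\Theta^Z_1$ and a.s. has no atoms. Its law determines $Z$ up to a positive factor. In case (ii), $\Theta$ is the Dirichlet process with parameter $\sigma$.

**Remark 3.1.** Some condition on $\sigma$ is needed. If $X$ lives on a line, then (1.1) already gives convergence.

### 3.2 Some corollaries

The first corollary says when the arcsine law itself survives in higher dimensions.

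**Corollary 3.1.** Let $\sigma$ be a probability measure on $\mathbb S$ without atoms. Then
$$
\Theta_t(C)\Rightarrow\operatorname{Beta}\big(\sigma(C),1-\sigma(C)\big)\quad\text{for every Borel }C\subset\mathbb S\text{ with }\sigma(\partial C)=0
$$
if and only if (ii) holds with this $\sigma$. The beta law is read as a point mass when $\sigma(C)\in\{0,1\}$.

*Proof.* These beta laws are the marginals of the Dirichlet process, so (ii) is sufficient.

Conversely, their first two moments are $\sigma(C)$ and $\sigma(C)(1+\sigma(C))/2$. By polarization, $\mathbb E\Theta_t^{\otimes2}$ converges to a measure with marginals $\sigma$ and mass $\frac12$ on the diagonal. Apply Lemma 4.1 below with $n=1$. By symmetry, for two independent copies $Y_1,Y_2$ of $X_{te}$ and each $\varepsilon>0$,
$$\mathbb P(\varepsilon<|Y_2|/|Y_1|<1/\varepsilon)\to0.$$
This implies (4.1), and Proposition 4.2 gives (ii). ∎

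**Corollary 3.2.** Theorem 3.1 and Corollary 3.1 hold for every random walk $(S_n)$ in $\mathbb R^d$, with $n^{-1}\sum_{k<n}\delta_{\theta(S_k)}$ in place of $\Theta_t$ and the step law in place of $\Pi$.

*Proof.* Let $X$ be the walk run with independent standard exponential holding times. By Chebyshev's inequality, the integrals of a bounded function against $\Theta_n$ and against the empirical measure differ by a term tending to $0$ in probability. Moreover, $X$ and $(S_n)$ have the same stable limits. ∎

## 4 Proof of Theorem 3.1 in the slowly varying case

In this section $Y_1,Y_2,\dots$ are independent copies of $X_{te}$. Their partial sums $S_j$ have the joint law of the $X_{t\Gamma_j}$. We will link case (ii) to the condition
$$
\lim_{t\to\infty}\ \sup_{r>0}\ \mathbb P\big(r\le|X_{te}|\le Mr\big)=0\qquad\text{for every }M>1.\tag{4.1}
$$

Suppose that $\theta(X_{te})\Rightarrow\sigma$, where $\sigma$ has no atoms. Let $Y,Y'$ be independent copies of $X_{te}$ and $X_{cte}$, with $c>0$ fixed. Their directions are asymptotically independent, and $\sigma\otimes\sigma$ gives no mass to pairs on a common line. Hence
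$$
\lim_{\delta\downarrow0}\limsup_{t\to\infty}\mathbb P\big(|\pi_YY'|\le\delta|Y'|\big)=0.\tag{4.2}
$$
Outside the event in (4.2), $|Y+Y'|\ge\delta\max(|Y|,|Y'|)$. So independent increments do not cancel.

**Lemma 4.1.** Suppose that $\mathbb E\Theta_t^{\otimes(n+1)}$ converges weakly to a measure whose marginals $\sigma$ have no atoms. Let $\Delta_n$ be the mass of the diagonal under this measure. Then
$$
\lim_{\varepsilon\downarrow0}\limsup_{t\to\infty}\Big|\mathbb P\big(|Y_j|\le\varepsilon|Y_1|\text{ for }2\le j\le n+1\big)-\Delta_n\Big|=0.
$$

*Proof.* Let $D_\varepsilon$ be the event that $\{\theta(S_1),\dots,\theta(S_{n+1})\}$ has diameter at most $\varepsilon$. By Lemma 2.2(a), $\mathbb P(D_\varepsilon)$ tends to $\Delta_n$ in the same iterated sense. Also $\mathbb P(Y_1=0)\to0$.

If $Y_1\neq0$ and $|Y_j|\le\varepsilon|Y_1|$ for all $j\ge2$, then $D_{4n\varepsilon}$ occurs, by (2.1).

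Conversely, on $D_\varepsilon$, (2.1) gives $|\pi_{Y_1}Y_j|\le2\varepsilon\sum_i|Y_i|$. Suppose also that $|\pi_{Y_1}Y_j|>\delta|Y_j|$ for all $j\ge2$, and that $\varepsilon\le\delta/(4n)$. Summing over $j$ yields $\sum_{j\ge2}|Y_j|\le4n\varepsilon|Y_1|/\delta$. Now use (4.2). ∎

**Proposition 4.1.** If (A) holds and $\Theta$ has an atom with positive probability, then (4.1) holds.

*Proof.* Let $F_t$ be the distribution function of $|X_{te}|$. The probability in Lemma 4.1 is the $n$th moment of $F_t(\varepsilon|X_{te}|)$. So there is a law $\nu$ on $[0,1]$, with moments $\Delta_n$, such that for every sequence $t_k\to\infty$,
$$
F_{t_k}\big(\varepsilon_k|X_{t_ke}|\big)\Rightarrow\nu\quad\text{whenever }\varepsilon_k\downarrow0\text{ slowly enough.}\tag{4.3}
$$
By assumption $\Delta_1>0$.

Suppose that (4.1) fails. A diagonal argument gives $t_k\to\infty$ and $r_k>0$ such that
$$|X_{ct_ke}|/r_k\Rightarrow L_c\ \text{ in }[0,\infty]\quad\text{for every rational }c>0,$$
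and $\mathbb P(0<L_1<\infty)>0$. Put $z(c)=\mathbb P(L_c=0)$ and $w(c)=\mathbb P(L_c<\infty)$.

For $c<c'$, the variable $c'e$ has the law of $ce_1+Bc'e_2$, where $B$ is an independent Bernoulli variable with mean $1-c/c'$. Since increments do not cancel, both $f=z$ and $f=w$ satisfy
$$
f(c')=f(c)\Big[\frac c{c'}+\Big(1-\frac c{c'}\Big)f(c')\Big].
$$
Thus $(1/f(c)-1)/c$ is constant. That is,
$$
w(c)=\frac1{1+\kappa c},\qquad z(c)=\frac1{1+\Lambda c},\qquad 0\le\kappa<\Lambda\le\infty .
$$

Apply (4.3) to the sequence $ct_k$, realizing the convergence to $L_c$ almost surely. For slowly decreasing $\varepsilon_k$, the variable in (4.3) behaves as follows, in probability:

- on $\{0<L_c<\infty\}$ it tends to $z(c)$;
- on $\{L_c=0\}$ it is asymptotically at most $z(c)$;
- on $\{L_c=\infty\}$ it is asymptotically at least $w(c)$.

If $\Lambda<\infty$, then $\nu(\{z(c)\})\ge w(c)-z(c)$ for every rational $c\in[1,2]$. These are infinitely many distinct atoms whose masses are bounded below, which is impossible.

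If $\Lambda=\infty$, then $\nu(\{0\})=w(c)$ for every $c$. This forces $\kappa=0$ and $\nu=\delta_0$, contradicting $\Delta_1>0$. ∎

We need some notation for the large jumps. Suppose that $\bar\Pi$ is positive and slowly varying, and let $J_t$ be a largest jump of $X$ on $[0,t]$. Apply Lemma 2.1(c) to the norms of the jumps exceeding $1$. The rest of $X_t$ is $O(t)$ in probability, while $|J_t|/t\to\infty$. Hence
$$
\theta(X_t)-\theta(J_t)\to0\quad\text{in probability.}\tag{4.4}
$$

Give each jump $x$ with $|x|>1$ the mark $\bar\Pi(|x|)+U\,\Pi(\{y:|y|=|x|\})$, with an independent uniform $U$ for each jump. The marks have Lebesgue intensity on $(0,\bar\Pi(1))$, and we take $J_t$ to be the jump with the smallest mark. Let $\sigma_\lambda$ be the law of the direction of a jump with mark $\lambda$.

Slow variation gives $\bar\Pi(r-)\sim\bar\Pi(r)$. The convergence in (ii) is therefore equivalent to
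$$
\frac1\lambda\int_0^\lambda\sigma_u\,du\Rightarrow\sigma\qquad(\lambda\downarrow0).\tag{4.5}
$$

**Proposition 4.2.** If (4.1) holds and $\theta(X_{te})\Rightarrow\sigma$, where $\sigma$ has no atoms, then (ii) holds.

*Proof.* Let $X^r$ be $X$ with its jumps of norm greater than $r$ removed. Put
$$
h(r)=\bar\Pi(r)+r^{-2}\,\mathbb E|X_1^r-\mathbb EX^r_1|^2+r^{-1}|\mathbb EX^r_1|,\qquad t=1/h(r).
$$
Then $t\to\infty$ as $r\to\infty$.

The processes $X^{2r}_{t\,\cdot}/r$ have uniformly bounded jumps, means and variances. They therefore converge along subsequences, together with their means and variances. On this time scale the removed jumps arrive independently, at rate at most $1$. So a non-zero limit would contradict (4.1).

Hence the means and variances tend to $0$. This gives $h(r)\sim\bar\Pi(r)\sim\bar\Pi(2r)$, so $\bar\Pi$ is positive and slowly varying.

For continuous $f$ and $c>0$, (4.4) now gives
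$$
\int_0^{t\bar\Pi(1)}\frac{c}{(1+c\lambda)^2}\,\sigma_{\lambda/t}(f)\,d\lambda\to\sigma(f)\qquad(t\to\infty).
$$
By uniqueness for the Stieltjes transform, every weak-$*$ limit of $\lambda\mapsto\sigma_{\lambda/t}(f)$ in $L^\infty(0,\infty)$ is the constant $\sigma(f)$. This proves (4.5). ∎

**Proposition 4.3.** If (ii) holds, then $\Theta_t$ converges in law to the Dirichlet process with parameter $\sigma$.

*Proof.* Associate with a jump $x$ at time $s$, with mark $\lambda$, the point $(s/t,\,t\lambda,\,\theta(x))$. By (4.5), these points converge to a Poisson process with intensity $ds\,d\lambda\,\sigma(du)$. By (4.4), the finite-dimensional laws of $\theta(X_{t\,\cdot})$ converge to those of the direction of the lowest point so far. The occupation measures converge as in Lemma 2.2(b).

The lowest point over $[0,1]$ occurs at a uniform time and has an independent direction with law $\sigma$. Before that time the picture is the same, rescaled. Thus the limit is
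$$\sum_jV_j\prod_{i<j}(1-V_i)\,\delta_{u_j},$$
with independent uniform $V_j$ and independent $u_j$ of law $\sigma$. This is the Dirichlet process [18]. ∎

## 5 Proof of Theorem 3.1

Fix the law of a random measure $\Theta$ that a.s. has no atoms, and put $\sigma=\mathbb E\Theta$. Define
$$
\mathcal C=\{\text{Lévy processes }Z:\ \Theta^Z_T\overset d=\Theta\text{ for every }T>0\}.
$$
This class is invariant under scaling of time and of space. For $Z\in\mathcal C$, let $b_T$ be a median of $|Z_{Te}|$. We will show that $\mathcal C$, if non-empty, consists of the positive multiples of one strictly stable process.

### 5.1 Compactness

**Lemma 5.1.** Let $Z^k$ be Lévy processes with $\Theta_T^{Z^k}\Rightarrow\Theta$ for every $T>0$, and let $r_k$ be a median of $|Z^k_e|$. Then a subsequence of $Z^k/r_k$ converges to some $Z\in\mathcal C$ for which $1$ is a median of $|Z_e|$.

*Proof.* Let $Y,Y'$ be independent copies of $Z^k_e$. By (2.1) and Lemma 2.2(a), $\mathbb P(Y=0)\to0$ and
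$$
\limsup_k\mathbb P(|Y'|\le\varepsilon|Y|)\le\mathbb E\,\Theta^{\otimes2}\{(u,v):|u-v|\le2\varepsilon\}.
$$
The right side tends to $0$ with $\varepsilon$.

Each of $\mathbb P(|Y|\le\varepsilon r_k)$ and $\mathbb P(|Y|\ge r_k/\varepsilon)$ is at most $2\mathbb P(|Y'|\le\varepsilon|Y|)$. So $\log(|Y|/r_k)$ is tight.

The characteristic function of $Y/r_k$ is $1/(1+\psi_k(\xi/r_k))$. Hence the exponents of $Z^k/r_k$ are equicontinuous at $0$, and a subsequence converges to a Lévy process $Z$ with $\mathbb P(Z_e=0)=0$. Lemma 2.2(b) shows that $Z\in\mathcal C$. ∎

The lemma applies to every sequence in $\mathcal C$. In particular, for each $c>0$ there is $C_c$ such that
$$
C_c^{-1}\le b_{cT}/b_T\le C_c\qquad\text{for all }Z\in\mathcal C,\ T>0.\tag{5.1}
$$

A *small-time limit* of $Z\in\mathcal C$ is a non-zero limit of $Z_{T_k\cdot}/r_k$, where $T_k\to0$ and $r_k>0$. By Lemma 5.1, such limits exist and belong to $\mathcal C$, and necessarily $r_k\asymp b_{T_k}\to0$. By a diagonal argument, a small-time limit of a small-time limit of $Z$ is again a small-time limit of $Z$.

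Every $Z\in\mathcal C$ lives in the linear span $V$ of the support of $\sigma$, and $\dim V\ge2$. From now on we work in $V$. For $\xi\in V\setminus\{0\}$,
$$\mathbb P(\xi\cdot Z_{Te}=0)=\sigma(\xi^\perp)<1\quad\text{for all }T>0.$$
Letting $T\to0$ shows that $\xi\cdot Z$ is not compound Poisson. By Lemma 2.1(a), $\xi\cdot Z_e$ has no atoms.

**Lemma 5.2.** There are $C,\eta>0$ such that, for all $Z\in\mathcal C$, all $T,r>0$ and all unit vectors $\xi\in V$,
$$
\mathbb P\big(|\xi\cdot Z_{Te}|\le r\,b_T\big)\le Cr^\eta .
$$

*Proof.* There is $r_0>0$ such that $\sup_x\mathbb P(|\xi\cdot Z_{Te}-x|\le r_0b_T)\le\frac12$ for all $Z,T,\xi$. Otherwise Lemma 5.1 would give a member of $\mathcal C$ with an atom in some projection.

Let $N=2^j$. The variable $Z_{Te}$ has the law of a sum of $G$ independent copies of $Z_{Te/N}$, where $G$ is an independent geometric variable with mean $N$. By Lemma 2.1(b),
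$$
\mathbb P\big(|\xi\cdot Z_{Te}|\le r_0b_{T/N}\big)\le C\,\mathbb EG^{-1/2}\le C'2^{-j/2}.
$$
Finally, $b_{T/N}\ge C_2^{-j}b_T$ by (5.1). ∎

### 5.2 Mass in a small cap

Choose a point $\vartheta$ according to $\Theta$. Let $\mu_\varepsilon$ be the image of $\Theta$ under $u\mapsto(u-\vartheta)/\varepsilon$, and let $\mathsf P_\varepsilon$ be the law of $(\vartheta,\mu_\varepsilon)$. This law depends only on the law of $\Theta$.

Let $\mathcal M$ be the compact space of sub-probability measures on $V$, with the vague topology. Then $\mathcal X=\mathbb S\times(\mathcal M\setminus\{0\})$ is locally compact. The following formula is proved in Appendix A.

**Proposition 5.1.** Let $Z\in\mathcal C$ have Lévy measure $\Pi$, and let $Z'=\lim Z_{T_k\cdot}/r_k$ be a small-time limit. For $c>0$, define a measure on $\mathcal X$ by
$$
\mathsf M_c(\Phi)=c\int\Pi(dy)\int_0^1dm\int_0^mds\ \mathbb E\,\Phi\Big(\theta(y),\ \int_0^m\delta_{\pi_y(Z'_{cu}-Z'_{cs})/|y|}\,du\Big).\tag{5.2}
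$$
Then $\mathsf M_c$ is a Radon measure, and $T_k^{-1}\mathsf P_{r_k}\to\mathsf M_c$ vaguely on $\mathcal X$. In particular, $\mathsf M_c$ does not depend on $c$.

**Proposition 5.2.** If some member of $\mathcal C$ has no jumps, then $\mathcal C$ consists of the positive multiples of one centred Brownian motion.

*Proof.* A member without jumps has no drift, since otherwise its angular occupation measure would tend to a point mass. Apply Proposition 5.1 to it with $r_k=\sqrt{T_k}$. This gives $\varepsilon^{-2}\mathsf P_\varepsilon\to0$ vaguely as $\varepsilon\to0$.

Suppose that another member had $\Pi\ne0$. Then $T_k^{-1}\mathsf P_{r_k}$ would have a non-zero limit, while $r_k^2=O(T_k)$ by (2.2). This is a contradiction.

So all members are centred Brownian motions. The density of $\sigma$ on the unit sphere of $V$ is proportional to $(u\cdot Q^{-1}u)^{-(\dim V)/2}$. It determines $Q$ up to a factor. ∎

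### 5.3 Identifying the process

The next law of large numbers, proved in Appendix B, lets us read $|y|$ from the measure in (5.2).

**Lemma 5.3.** Let $W^j$ be real Lévy processes whose exponents converge locally uniformly to $\varphi$, where $\operatorname{Re}\varphi>0$ off $0$. Let $L_j\to\infty$. For every $v>0$,
$$
\frac1{L_j}\int_1^2\Big|\int_0^{L_j}e^{iv\zeta W^j_s}ds\Big|^2d\zeta\ \longrightarrow\ 2\int_1^2\operatorname{Re}\frac1{\varphi(v\zeta)}\,d\zeta\qquad\text{in }L^2 .
$$

**Proposition 5.3.** If every member of $\mathcal C$ has jumps, then every member is strictly stable.

*Proof.* Fix $Z\in\mathcal C$.

*Step 1. Choice of limits.* For a Lévy process $Y$, let $D(Y)$ be the subspace of those $\xi\in V$ for which $\xi\cdot Y$ is deterministic. This subspace can only grow on passing to a small-time limit.

Choose a small-time limit $Z'$ of $Z$ for which $D=D(Z')$ has maximal dimension. Then choose small-time limits
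$$
Z''=\lim Z'_{\tau_j\cdot}/\beta_j,\qquad Z'''=\lim Z''_{\tau'_j\cdot}/\beta'_j .
$$
These, and all their small-time limits, have the same subspace $D$.

For $\xi\notin D$, the exponents of $\xi\cdot Z''$ and $\xi\cdot Z'''$ have positive real part off $0$. Indeed, a zero of the real part would make the projection a compound Poisson process plus a drift. It would then be deterministic in every small-time limit, contrary to $\xi\notin D$.

*Step 2. Reading the radius.* Choose measurably a unit vector $\xi(\theta)\in V$ orthogonal to $\theta$. For $(\theta,\mu)\in\mathcal X$ and rational $v>0$, define $f_v$ and $a_\theta$ as follows.

If $\xi(\theta)\notin D$, let $\varphi$ be the exponent of $\xi(\theta)\cdot Z''$. With $\hat\mu$ the Fourier transform of $\mu$, put
$$
f_v(\theta,\mu)=\lim_j\frac1{\tau_j\,\mu(V)}\int_1^2\Big|\hat\mu\Big(\frac{v\zeta}{\beta_j}\,\xi(\theta)\Big)\Big|^2d\zeta,\qquad a_\theta(v)=2\int_1^2\operatorname{Re}\frac1{\varphi(v\zeta)}\,d\zeta .\tag{5.3}
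$$

If $\xi(\theta)\in D$, then $\xi(\theta)\cdot Z'_s=ps$ with $p\ne0$. Let $\ell$ be the length of the smallest interval carrying the projection of $\mu$ on $\xi(\theta)$. Put $f_v=|p|\,\mu(V)/(v\ell)$ and $a_\theta(v)=1/v$.

In both cases $a_\theta$ is positive and continuous. We claim that, with $(\theta,\mu)$ parametrized as in (5.2),
$$
f_v=\frac1c\,a_\theta\Big(\frac v{|y|}\Big)\quad\text{almost everywhere, for }c=1,2,3.\tag{5.4}
$$
In the second case this follows from $\mu(V)=m$ and $\ell=|p|cm/|y|$.

In the first case put $W^j=\xi(\theta)\cdot Z'_{\tau_j\cdot}/\beta_j$ and $L_j=cm/\tau_j$. Then
$$
\Big|\hat\mu\Big(\frac{v\zeta}{\beta_j}\xi(\theta)\Big)\Big|=\frac{\tau_j}c\,\Big|\int_0^{L_j}e^{iv\zeta W^j_u/|y|}du\Big| .
$$
Lemma 5.3 gives (5.4) locally in measure. We pass to a subsequence of $j$ along which the convergence holds almost everywhere, for all rational $v$ and $c=1,2,3$.

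*Step 3. The functions $a_\theta$ are powers.* Since $\mathsf M_1=\mathsf M_2=\mathsf M_3$, the three descriptions (5.4) hold simultaneously almost everywhere. Hence for $\Pi$-almost every $y$, with $\theta=\theta(y)$, there are $\gamma_2,\gamma_3>0$ such that
$$
a_\theta(\gamma_cv)=a_\theta(v)/c\qquad(v>0,\ c=2,3).
$$
Put $A(x)=\log a_\theta(e^x)$. As $x\to\infty$, $A(x)/x$ tends to $-\log c/\log\gamma_c$ for both values of $c$. Call this common value $-\alpha(\theta)$; it is not zero.

The continuous function $A(x)+\alpha(\theta)x$ has the incommensurable periods $\log2/\alpha(\theta)$ and $\log3/\alpha(\theta)$. So it is constant, and $a_\theta(v)=a_\theta(1)v^{-\alpha(\theta)}$.

By the definition of $Z'''$ and Step 1, $a_\theta(1/\beta'_j)/\tau'_j$ has a positive finite limit, in both cases of Step 2. Therefore $\alpha(\theta)=\lim\log\tau'_j/\log\beta'_j$. This is a positive number $\alpha$ that does not depend on $\theta$.

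*Step 4. Homogeneity.* Now $f_1/a_\theta(1)=|y|^\alpha/c$. For Borel $B\subset\mathbb S$ and $x>0$,
$$
\mathsf M_c\big(\theta\in B,\ f_1/a_\theta(1)>x\big)=\frac c2\,\Pi\big(\theta(y)\in B,\ |y|^\alpha>cx\big).
$$
So the right-continuous function $x\mapsto x\,\Pi(\theta(y)\in B,\ |y|^\alpha>x)$ is invariant under multiplication of $x$ by $2$ and by $3$. It is therefore constant. Thus $\Pi$ is the Lévy measure of an $\alpha$-stable process, and $\alpha<2$.

If $Q\ne0$, then $Z_{T\cdot}/\sqrt T$ would converge as $T\to0$ to a member of $\mathcal C$ without jumps. So $Q=0$ and $Z$ is stable.

Suppose that $Z$ is not strictly stable. Then, for some $g\ne0$, either $\alpha\ne1$ and $Z_t-gt$ is strictly stable, or $\alpha=1$ and $Z_T\overset d=TZ_1+gT\log T$. In each case the deterministic term dominates as $T\to0$ or as $T\to\infty$. This would make $\sigma$ a point mass. ∎

**Proposition 5.4.** Any two strictly stable processes $Z,\tilde Z\in\mathcal C$ of indices less than $2$ are, in law, positive multiples of each other.

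*Proof.* Apply Proposition 5.1 to $Z$ with $T_k=r_k^\alpha$ and $Z'=Z$. It shows that $\varepsilon^{-\alpha}\mathsf P_\varepsilon$ converges to the non-zero measure $\mathsf M_1$. Hence $Z$ and $\tilde Z$ have the same index and the same $\mathsf M_1$.

Write $\Pi(\theta(y)\in B,\ |y|>x)=H(B)x^{-\alpha}$, and define $\tilde H$ likewise. The measures $H$ and $\tilde H$ have the same null sets, namely those of the first marginal of $\mathsf M_1$. So their supports span the same subspace $U$. Recall that
$$
\operatorname{Re}\psi(\xi)=c_\alpha\int|\xi\cdot u|^\alpha H(du),\qquad c_\alpha>0 .
$$
For $\xi\notin U^\perp$, Lemma 2.1(d) shows that $\arg\psi(\xi)$ is determined by $\sigma\{u:\xi\cdot u>0\}$. Consequently
$$
\tilde\psi(\xi)=\rho(\xi)\psi(\xi),\qquad \rho(\xi)=\frac{\int|\xi\cdot u|^\alpha g(u)H(du)}{\int|\xi\cdot u|^\alpha H(du)},\qquad g=\frac{d\tilde H}{dH}.\tag{5.5}
$$
It suffices to prove that $\rho$ is constant. This is clear if $\dim U=1$.

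Suppose that $\dim U\ge2$. Use (5.3) for both processes, with the same $\tau_j=\beta_j^\alpha$ and with $\xi(\theta)\in U$. For $Z$ it gives $f_1=C_\alpha|y|^\alpha\operatorname{Re}(1/\psi(\xi(\theta)))$. Hence
$$
\mathsf M_1(\theta\in B,\ f_1>1)=\frac{C_\alpha}2\int_B\operatorname{Re}\frac1{\psi(\xi(\theta))}\,H(d\theta).
$$
Comparing with the same formula for $\tilde Z$ gives $g(\theta)=\rho(\xi(\theta))$ for $H$-almost every $\theta$. Now use countably many selections $\xi(\theta)$ and the continuity of $\rho$. For $H$-almost every $\theta$ we obtain
$$
g(\theta)=\rho(\xi)\quad\text{for all unit vectors }\xi\in U\cap\theta^\perp.\tag{5.6}
$$

Let $g^*$ be the essential supremum of $g$. By (5.6) and compactness, $\rho(\xi)=g^*$ for some unit vector $\xi\in U$. By (5.5), $g=g^*$ almost everywhere off $\xi^\perp$, and this set has positive measure.

Choose in it a point $\theta_0$ at which $g=g^*$ and (5.6) holds. Then $\rho=g^*$ on the unit vectors of $U\cap\theta_0^\perp$. By (5.5), $g=g^*$ almost everywhere off $\{\pm\theta_0\}$. By (5.6), the same holds almost everywhere on $\{\pm\theta_0\}$. So $\rho=g^*$, and $\tilde\psi=g^*\psi$ everywhere by continuity. ∎

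*Proof of Theorem 3.1.* Assume (A). If $\Theta$ has an atom with positive probability, Propositions 4.1 and 4.2 give (ii).

Otherwise, let $b_t$ be a median of $|X_{te}|$. By Lemma 5.1, every sequence $t_k\to\infty$ has a subsequence along which $X_{t_k\cdot}/b_{t_k}$ converges to some $Z\in\mathcal C$ for which $1$ is a median of $|Z_e|$. By Propositions 5.2–5.4, $\mathcal C$ consists of the multiples of one strictly stable process.

The variable $|Z_e|\overset d=e^{1/\alpha}|Z_1|$ has a positive density on $(0,\infty)$, so exactly one multiple has median $1$. Hence $X_t/b_t\Rightarrow Z_1$. Since $\sigma$ has no atoms, $Z$ is not confined to a line. This is (i).

Conversely, assume (i). Then $X_{t\,\cdot}/b_t\to Z$. For each $x\ne0$, the process $\pi_xZ$ is non-zero and strictly stable, so $\mathbb P(\pi_xZ_e=0)=0$. Lemma 2.2 now shows that $\Theta_t\Rightarrow\Theta_1^Z$, and that this measure a.s. has no atoms. Its law determines $Z$ up to a factor, by Propositions 5.2 and 5.4.

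Case (ii) is Proposition 4.3. ∎

## 6 Examples

**Example 6.1.** Let $X$ be a rotation-invariant compound Poisson process in $\mathbb R^d$, $d\ge2$, with $\bar\Pi(r)=r^{-1}(2+\sin\log r)$ for $r\ge1$. The occupation fraction of every half-space with $0$ on its boundary converges to the arcsine law. Also $\mathbb E\Theta_t$ converges to the uniform law on $\mathbb S$, so the direct analogue of (1.1) holds for every cone.

However, $X$ is not attracted to a stable law and $\bar\Pi$ is not slowly varying. By Theorem 3.1, $\Theta_t$ has no limit in law.

**Example 6.2.** Let $X$ be a planar rotation-invariant process with $\bar\Pi(r)\sim1/\log r$. The fraction of time spent in a sector of angle $2\pi p$ converges to Beta$(p,1-p)$. For a quadrant the limit is Beta$(\frac14,\frac34)$, in contrast with the Brownian case studied in [5].

## 7 Conclusion

On the line, convergence of the occupation fraction requires only that its mean converge. In higher dimensions, joint convergence for all cones to a limit that charges no fixed direction forces attraction to a strictly stable law or slow variation of the jump tail. Only slow variation preserves the arcsine law for every cone.

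Limits whose mean has atoms are not classified here. They include the one-dimensional case. We do not know whether such a limit, if it is not carried by a single line, must be a Dirichlet process.

## Appendix A. The proof of Proposition 5.1

Fix $c>0$ and put $T=cT_k$, $\varepsilon=r_k$. By (5.1), $\varepsilon\asymp b_T$. Realize $\Theta$ as $\Theta_T^Z$, and $\vartheta$ as the direction of $Z$ at an independent uniform time in $[0,T]$.

Let $\Phi:\mathcal X\to[0,1]$ be continuous with compact support, and extend it by $0$ to $\mu=0$. For some $R$, its support lies in $\{\mu(B_R)\ge1/R\}$, where $B_R$ is the ball of radius $R$ about $0$. Hence $\Phi\le(R\,\mu(B_R))^n$ for every $n$. Fix $n$ with $\eta(n-1)\ge3$.

For $\delta>0$, let $N_\delta$ be the number of jumps of norm greater than $\delta$ in $[0,T]$. Let $\bar Z$ be $Z$ with all jumps of that size removed. Constants $C$ below do not depend on $k$, $\delta$ or $x$.

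*Step 1. No large jump.* We claim that
$$
\lim_{\delta\downarrow0}\limsup_k\ T^{-1}\,\mathbb E\big[\Phi(\vartheta,\mu_\varepsilon);\,N_\delta=0\big]=0.\tag{A.1}
$$
Let $M=\sup_{s\le T}|Z_s|$ and $0<x\le\frac12$. Doob's inequality and the fourth moment of $\bar Z_T$ give
$$
\limsup_k\,T^{-1}\,\mathbb P(N_\delta=0,\ M>x)\le Cx^{-4}\int_{|y|\le\delta}|y|^4\,\Pi(dy).\tag{A.2}
$$

Next, $\mathbb E[\mu_\varepsilon(B_R)^n;\,M\le x]$ is at most the probability of the following event. At $n+1$ independent uniform times in $[0,T]$, the positions of $Z$ have norm at most $x$ and their directions are pairwise within $2R\varepsilon$.

The density of the ordered times is at most a constant multiple of the density of $(T\Gamma_1,\dots,T\Gamma_{n+1})$. We may therefore replace the positions by the partial sums of independent copies $Y_1,\dots,Y_{n+1}$ of $Z_{Te}$.

Let $\xi\in V$ be a unit vector orthogonal to $Y_1$, chosen measurably. On the event just described, let $|Y_j|$ be the largest of the norms. Then $|Y_j|\le2x$, and by (2.1),
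$$
|\xi\cdot Y_i|\le4R(n+1)\,\varepsilon\,|Y_j|\quad\text{for all }i.
$$
Condition on $Y_1$ and $Y_j$, and apply Lemma 5.2 to $n-1$ of the other increments. Summing over $j$ and using (2.2),
$$
\mathbb E\big[\Phi;\,M\le x\big]\le C\,\mathbb E\big[|Y_1|^{3};\,|Y_1|\le2x\big]\le CxT.\tag{A.3}
$$
In (A.2) and (A.3), let $\delta\to0$ and then $x\to0$. This proves (A.1).

*Step 2. One large jump.* We have $\mathbb P(N_\delta\ge2)=O(T^2)$ and $\mathbb P(N_\delta=1)/T_k\to c\,\bar\Pi(\delta)$.

Given $N_\delta=1$, the jump $y$ has law $\Pi(dy;|y|>\delta)/\bar\Pi(\delta)$. It occurs at time $(1-m)T$, with $m$ uniform on $[0,1]$, and $(y,m)$ is independent of $\bar Z$. Since $\bar Z_{T_k\cdot}/\varepsilon\to Z'$, we may assume that this convergence holds almost surely in Skorokhod space.

Then $\Theta_T^Z$ converges to
$$(1-m)\,\Theta^{Z'}_{c(1-m)}+m\,\delta_{\theta(y)}.$$
The first term a.s. has no atoms, because $Z'\in\mathcal C$.

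If the sampled time precedes the jump, then $\vartheta$ converges to a point that is a.s. not an atom of this limit. So $\mu_\varepsilon\to0$ vaguely, and $\Phi\to0$.

If the sampled time is $(1-m+s)T$ with $0<s<m$, then $\vartheta\to\theta(y)$. The path before the jump contributes nothing to the vague limit of $\mu_\varepsilon$. For the path after the jump we use
$$
\frac{\theta(y+\varepsilon z)-\theta(y+\varepsilon z')}{\varepsilon}\to\frac{\pi_y(z-z')}{|y|},
$$
which holds locally uniformly in $z,z'$. By stationarity of increments, $\mu_\varepsilon$ converges in law to the measure in (5.2).

Thus $T_k^{-1}\mathbb E[\Phi;N_\delta\ge1]$ converges to the right side of (5.2) with $\Pi$ restricted to $\{|y|>\delta\}$. Let $\delta\downarrow0$. By (A.1) and monotone convergence, $\mathsf M_c(\Phi)$ is finite and $T_k^{-1}\mathsf P_{r_k}(\Phi)\to\mathsf M_c(\Phi)$. ∎

## Appendix B. The proof of Lemma 5.3

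By rescaling we may take $v=1$. Let $\varphi_j$ be the exponent of $W^j$, write $L=L_j$, and put
$$I(\zeta)=\Big|\int_0^Le^{i\zeta W^j_s}ds\Big|^2 .$$
There is $\kappa>0$ such that $\operatorname{Re}\varphi_j\ge\kappa$ on $[1,2]$ for large $j$. Uniformly on $[1,2]$,
$$
\mathbb EI(\zeta)=2\operatorname{Re}\int_0^L(L-u)e^{-u\varphi_j(\zeta)}du=2L\operatorname{Re}\frac1{\varphi_j(\zeta)}+O(1).
$$

The covariance of $I(\zeta)$ and $I(\zeta')$ is the integral over $[0,L]^4$ of the covariance of $e^{i\zeta(W^j_{s_1}-W^j_{s_2})}$ and $e^{i\zeta'(W^j_{s_3}-W^j_{s_4})}$. The integrand vanishes when the two time intervals are disjoint.

Otherwise, let $g_1,g_2,g_3$ be the successive gaps between the four times, and put $\rho_j=\min_\pm\operatorname{Re}\varphi_j(\zeta\pm\zeta')$. The outer gaps lie in one interval only, and the middle gap lies in both. So the integrand has modulus at most
$$
e^{-\kappa g_1-\rho_jg_2-\kappa g_3}+e^{-\kappa(g_1+g_2+g_3)} .
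$$
It follows that
$$
L^{-2}\,|\operatorname{Cov}(I(\zeta),I(\zeta'))|\le CL^{-1}\big(1+\min(L,1/\rho_j)\big).
$$
This is bounded, and it tends to $0$ whenever $\zeta\ne\zeta'$. By dominated convergence, the variance of $L^{-1}\int_1^2I(\zeta)\,d\zeta$ tends to $0$. ∎
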